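\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\setlist[enumerate]{label=\normalfont{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title[Gluck twists of generalized satellites]{Gluck twists of generalized satellite $2$-knots and twist-roll spun knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we extend Kim's formula for the Gluck twist along a satellite $2$-knot to satellites which also have classical knots as companions. It follows that the Gluck twist of $S^4$ along every twist-roll spun knot is standard; this was known for knots of unknotting number one. The same method standardizes the Gluck twists along all deform-spins of hyperbolic knots, as well as Miyazawa's homotopy $4$-sphere. The main tool is a new unknotting operation for classical knots.
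\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a $2$-knot in an oriented $4$-manifold $X$, that is, a smoothly embedded $2$-sphere with trivial normal bundle. The \emph{Gluck twist} $X_K$ is obtained by removing $\nu(K)\cong S^2\times D^2$ and regluing it by $(x,\theta)\mapsto(r_\theta(x),\theta)$, where $r_\theta$ is the rotation about the polar axis. When $X=S^4$ the result is a homotopy sphere. Whether it is always diffeomorphic to $S^4$ has been open since Gluck's paper \cite{Gluck}.

The answer is positive for spun knots \cite{Gluck}, for twist spun knots \cite{Gordon,Pao}, and for knots obtained from these by tube sums and $0$-concordance \cite{HMY,Melvin}. The next family is Litherland's twist-roll spun knots \cite{Litherland}, which Plotnick's methods \cite{Plotnick} do not reach. Here the best result is due to Naylor and Schwartz \cite{NS}, who treat the twist-roll spins of knots of unknotting number one. Their argument uses a theorem of \cite{JKRS} whose proof was recently repaired by Dukes \cite{Dukes}.

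Further examples come from the following construction.

\begin{definition}
Let $C\subset X$ and $P\subset S^4$ be $2$-knots, and let $\gamma$ be a loop in $S^4-P$. Identify the exterior of $\gamma$ with $\nu(C)$, preserving orientation. The image of $P$ is a \emph{satellite $2$-knot} with \emph{companion} $C$ and \emph{pattern} $P$. Its \emph{degree} is the linking number of $P$ and $\gamma$.
\end{definition}

Extending results of Hughes, Kim and Miller \cite{HKM} in degrees zero and one, Kim determined the Gluck twist along a satellite. Below, $P$ is regarded as lying in a $4$-ball in $X$.

\begin{theorem}[{\cite[Theorem 1.2]{Kim}}]\label{kim}
For a satellite $K\subset X$ with companion $C$ and pattern $P$, we have $X_K\cong X_P$ in even degree and $X_K\cong X_{C\#P}$ in odd degree.
\end{theorem}

We enlarge the construction by allowing classical knots as companions. Write $E_k$ for the exterior of a knot $k\subset S^3$, and $O$ for the unknot.

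\begin{definition}\label{torussat}
Let $T\subset X$ be a torus with an identification $\nu(T)=E_O\times S^1$. Suppose that a meridian of $O$ in $\partial E_O\times\{pt\}$ bounds an embedded disk $D$ in the exterior of $T$, and that the $S^1$ direction along $\partial D$ extends to a nowhere zero normal field on $D$. Let $X(k)$ be the result of replacing $E_O\times S^1$ by $E_k\times S^1$, matching meridians and longitudes. This is knot surgery \cite{FS98}, and $X(k)\cong X$ by Lemma \ref{zeroframed}. Hence a $2$-knot $K\subset X-\nu(T)$, viewed in $X(k)$, is a new $2$-knot in $X$. We call it a \emph{torus satellite} of $K$ with companion $k$.

The operation is \emph{admissible} if $K$ meets $D$ transversely in at most two points or, more generally, if $K$ is a tube sum in $X-\nu(T)$ of disjoint $2$-knots each of which does.
\end{definition}

\begin{definition}
Apply finitely many admissible torus satellite operations to $C\subset X$ and to $P\subset S^4$. Form a degree $n$ satellite of the resulting $2$-knots, and apply finitely many further admissible operations to it. We call the result a \emph{generalized satellite} of degree $n$ with companion $C$ and pattern $P$.
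\end{definition}

Our main theorem says that the classical companions, which are arbitrary, have no effect on the Gluck twist.

\begin{theorem}\label{main}
Admissible torus satellite operations preserve the diffeomorphism type of the Gluck twist. Consequently, for a generalized satellite $K\subset X$ of degree $n$ with companion $C$ and pattern $P$:
\begin{enumerate}
\item if $n$ is even, then $X_K\cong X_P$;
\item if $n$ is odd, then $X_K\cong X_{C\#P}$.
\end{enumerate}
\end{theorem}

With no torus satellite operations this is Theorem \ref{kim}, which we use in the proof. The new operations give new examples even when $C$ and $P$ are unknotted. Indeed, every twist-roll spin of every knot $k$ is a torus satellite of the unknotted sphere, with companion $k$ and $|K\cap D|=1$.

We can go further. A \emph{deformation} of $k$ is a diffeomorphism of $E_k$ fixing the boundary pointwise, and each deformation defines a deform-spun $2$-knot \cite{Litherland}. Call a deformation \emph{periodic} if it is isotopic to a map of finite order, by an isotopy which may move the boundary.

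\begin{theorem}\label{deform}
The Gluck twist of $S^4$ along the deform-spin of any knot by a periodic deformation is diffeomorphic to $S^4$. In particular, this holds for
\begin{enumerate}
\item the $m$-twist $n$-roll spin of every knot, for all $m,n\in\Z$;
\item every deform-spin of a hyperbolic knot.
\end{enumerate}
\end{theorem}

The two theorems combine to give the following.

\begin{corollary}
If $C$ and $P$ are $2$-knots as in Theorem \ref{deform}, then the Gluck twist of $S^4$ along any generalized satellite with companion $C$ and pattern $P$ is diffeomorphic to $S^4$.
\end{corollary}

Each twisted double of Gompf's manifolds $C_m(k)$ is either $S^4$ or the Gluck twist along a roll spin of $k$ (see \cite{NS}). So all of them are standard. This removes the unknotting number hypothesis from the partial answer in \cite{NS} to \cite[Question 2.2]{Gompf17}.

Miyazawa \cite{Miyazawa} showed that the double branched cover of the $1$-roll spin of the $(-2,3,7)$ pretzel knot is a homotopy $4$-sphere. Kuhrman \cite{Kuhrman} observed that it is a Gluck twist of $S^4$. Our method identifies it.

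\begin{theorem}\label{miyazawa}
Miyazawa's homotopy $4$-sphere is diffeomorphic to $S^4$.
\end{theorem}

The proofs have two parts. A disk which meets a $2$-knot twice survives the Gluck twist with its framing unchanged. Using such disks, we show that a pair of parallel strands of the companion $k$ may be passed through itself without changing the Gluck twist. The other part is three-dimensional: these restricted moves suffice to unknot every knot (Theorem \ref{unknotting}).

We do not know whether admissibility can be dropped from Theorem \ref{main}, or periodicity from Theorem \ref{deform}. The problem for arbitrary $2$-knots remains open.

\section{Proofs of Main Theorems}

Fix $\sigma\in SO(4)$ of finite order $p$, and let $G=\langle\sigma\rangle$ act on $S^3$. Theorem \ref{main}, and hence the twist-roll spun case, uses only $p=1$. The reader may assume this on a first reading.

A subset of $S^3$ is \emph{free} if its $p$ translates are pairwise disjoint. A \emph{$G$-knot} is an oriented invariant knot on which $G$ acts freely. All isotopies are equivariant, and all local moves are made on a free set and repeated on its translates. The points with nontrivial stabilizer form at most two circles, so an arc or a graph becomes free after a small perturbation.

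\begin{definition}
Let $U\subset S^3$ be a compact invariant $3$-dimensional submanifold. A \emph{handle} in $U$ is an embedding $b:D^2\times I\to U$ with free image and $b^{-1}(\partial U)=D^2\times\partial I$. We also write $b$ for its image. The derivative of $b$ along the core is a path in the frame bundle of $U$. Two handles which agree near $D^2\times\partial I$ are \emph{frame homotopic} if these paths are homotopic relative to their endpoints.

We call $b$ a \emph{strap} of a $G$-knot $k$ if $k\cap U$ consists of the two strands $b(\{\pm\frac12\}\times I)$ and their translates. The strap is \emph{coherent} if the two strands point in the same direction. A \emph{strap move} replaces $b$, together with its strands, by a frame homotopic handle. We write $k\sim k'$ if $k$ and $k'$ are related by strap moves and isotopy.
\end{definition}

Since $\pi_1SO(3)=\Z/2$, each homotopy class of cores carries two frame homotopy classes, and they differ by a full twist. Thus adding two full twists to a strap (a \emph{$4$-move}) is a strap move. So is passing a strap through itself or through one of its translates.

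\begin{theorem}\label{unknotting}
If two $G$-knots differ by a crossing change, then they are equivalent under $\sim$. In particular, for $p=1$ every knot can be unknotted by strap moves.
\end{theorem}

The proof needs one fact about groups.

\begin{lemma}\label{group}
Let $\Gamma$ be a group generated by finitely many conjugates of an element $\mu$. Suppose that for all conjugates $u,v$ of $\mu$,
\begin{enumerate}
\item $uv$ commutes with each of its conjugates, and
\item $(uv)^2=(vu)^2$.
\end{enumerate}
Then $\Gamma=\langle\mu\rangle$.
\end{lemma}

\begin{proof}
Let $\mu=u_1,\dots,u_r$ be conjugates of $\mu$ which generate $\Gamma$. By (i), the normal closure of each $\mu u_i$ is abelian. The product $\Gamma_0$ of these $r$ normal subgroups is nilpotent by Fitting's theorem. It contains $\mu^2$, and $\Gamma=\Gamma_0\langle\mu\rangle$. Hence $\Gamma_1=\langle\mu^2\rangle[\Gamma_0,\Gamma_0]$ is normal in $\Gamma$.

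In $\Gamma/\Gamma_1$ we have $u_i^2=1$. So conjugation by $\mu$ inverts $\mu u_i$, and (ii) reads $(\mu u_i)^4=1$. The abelian group $\Gamma_0/\Gamma_1$ is therefore generated by the elements $\mu u_i$, and $\Gamma/\Gamma_1$ is a finite $2$-group. Its abelianization is cyclic, so it is cyclic. Then all the $u_i$ have the same image, and $\Gamma_0=\Gamma_1$.

Thus $\mu^2$ generates the abelianization of the nilpotent group $\Gamma_0$. It follows that $\Gamma_0=\langle\mu^2\rangle$ and $\Gamma=\langle\mu\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unknotting}]
Identify a $G$-knot $k$ with $\R/p\Z$ so that $G$ acts by integer translations. A crossing change takes place between points $x,y\in k$ in different orbits. It has a sign, and a \emph{type} $\lfloor y-x\rfloor\in\Z/p$. Two pairs $(x,y)$ of the same type are related by an isotopy preserving $k$.

\smallskip
\emph{Step 1: crossing changes as fingers.}
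Fix $x$, $y$ and a sign, and choose small balls $B_x,B_y$ around $x,y$. Cut $k$ inside $B_x$, and lead the two ends to a disk in $\partial B_x$. Inside $B_y$, take an arc which runs from a disk in $\partial B_y$ once around $k$ and back.

Let $b$ be a handle joining these two disks in the complement of $k\cup GB_x\cup GB_y$, with a fixed germ at its ends. Joining the loose ends by the two strands of $b$ gives a $G$-knot $k^b$. For the appropriate germ, the knots $k^b$ are, up to isotopy, exactly the results of crossing changes of the given type and sign.

The homotopy classes $\alpha$ of cores of such handles form a torsor over $\pi=\pi_1(S^3-k)$, based at the end of $b$ on $\partial B_y$. Let $F(\alpha)$ be the set of $\sim$-classes of the knots $k^b$ with core in $\alpha$. Since $b$ is a strap of $k^b$, frame homotopic handles give equivalent knots. So $F(\alpha)$ has at most two elements, related by a full twist in $b$.

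\smallskip
\emph{Step 2: $F(\alpha)$ does not depend on $\alpha$.}
Consider the normal subgroup
\[
N=\{\omega\in\pi:\ F(\alpha g\omega g^{-1})=F(\alpha)\text{ for all $\alpha$ and all $g\in\pi$}\}.
\]
Suppose that $k'$ is obtained from $k$ by a strap move in $U$. Assume that $U$ misses $GB_x\cup GB_y$, and that paths in $S^3-k$ can be homotoped off $U$. We claim:
\begin{equation}\label{relator}
\text{a loop $\omega$ in $S^3-(k\cup U)$ which is trivial in $\pi_1(S^3-k')$ lies in $N$.}
\end{equation}
Given $\alpha$ and $g$, represent $g$ by a loop missing $U$. Represent either frame class over $\alpha$ by a handle $b$ missing $U$. Let $b'$ be a handle missing $U$ whose core follows that of $b$ and then $g\omega g^{-1}$. The two cores are homotopic in the complement of $k'$. After adding a full twist to $b'$ if necessary, $b$ and $b'$ are frame homotopic there. Therefore
\[
k^b\sim (k')^{b}\sim (k')^{b'}\sim k^{b'}.
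\]
Here the first and last equivalences are the given move in $U$, and the middle one is a strap move on the finger. Adding a full twist to both $b$ and $b'$ accounts for the other frame class. This proves \eqref{relator}.

Now let $\mu$ be the meridian at the base point, let $u,v$ be conjugates of $\mu$, and let $g\in\pi$. Choose paths from the base point to $k$ which define the meridians $u$ and $v$. After perturbation, their union is a free arc with ends on $k$ that misses $GB_x\cup GB_y$. A thin neighborhood of this arc gives a coherent strap $b_0$. Its strands have meridians $u$ and $v$, and the loop around it is $w=uv$. We apply \eqref{relator} to two moves.

First, make a $4$-move on $b_0$. In the new knot, the meridians at the two ends of the first strand are conjugate by $w^{\pm2}$. In $k$, both are equal to $u$. Hence $[u,w^2]\in N$, which says that $(uv)^2=(vu)^2$ in $\pi/N$.

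Second, isotope a piece of $b_0$ along a loop representing $g$, until it forms a crossing with another piece of $b_0$. This isotopy misses $GB_x\cup GB_y$, so it does not affect $F$ or $N$. The loops around the two pieces are $w$ and $g^{-1}wg$. Now change this crossing of the strap. Before the change, the Wirtinger loops around the lower piece on the two sides of the crossing are conjugate by the loop around the upper piece. After the change, they are equal. Hence $w$ commutes with $g^{-1}wg$ in $\pi/N$.

Both moves take place in a thin neighborhood of a graph and its translates, so the hypotheses of \eqref{relator} hold. By Lemma \ref{group}, $\pi=N\langle\mu\rangle$. Finally, rotating $B_y$ once about $k\cap B_y$ is an isotopy which changes $\alpha$ to $\alpha\mu^{\pm1}$. Thus $F$ is constant.

\smallskip
\emph{Step 3: crossing changes of type $0$.}
In type $0$ we may place $y$ just after $x$. By Step 2, we may then take $b$ to be a short unknotted handle with some twisting. So $k^b$ is $k$ with a twist knot tied at each point of an orbit. By $4$-moves in its twist region, a twist knot reduces to the unknot or a trefoil, and one more $4$-move unknots a trefoil. Hence $k^b\sim k$. This completes the proof when $p=1$.

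\smallskip
\emph{Step 4: the other types.}
Adding a full twist to $b$ is a crossing change of $k^b$ between the two strands of $b$. These strands are joined in $k^b$ by a free arc through the tip of the finger, so this change has type $0$. By Step 3, $F(\alpha)$ is a single class. Thus the class of the result of a crossing change depends only on the knot, the type and the sign.

It follows that two successive changes of the same type and sign preserve the class. Indeed, we may make the second change at the same place as the first, and together they form a $4$-move.

Assume inductively that changes of type $i-1$ preserve the class of every $G$-knot. Choose $0<\eta<\delta<\frac13$. Make a curl in $k$, so that an arc slightly larger than $[0,\eta]$ and its shift by $\delta$ form a coherent strap. Pass this strap, at the position $0$, through its translate by $i$, at the position $\eta$. This strap move consists of four crossing changes of the same sign, at the pairs
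\[
(0,\,i+\eta),\qquad(\delta,\,i+\delta+\eta),\qquad(0,\,i+\delta+\eta),\qquad(\delta,\,i+\eta).
\]
Their types are $i,i,i,i-1$. Let $k_1,\dots,k_4$ be the successive results. Then $k_1\sim k_3$ by the previous paragraph, $k_3\sim k_4$ by induction, and $k_4\sim k$. Hence $k_1\sim k$. So, for every $G$-knot, changes of type $i$ and of this sign preserve the class. Changes of the opposite sign are their inverses.
\end{proof}

\begin{remark}
Whether $4$-moves alone unknot every knot is Nakanishi's conjecture, which is open (see \cite{Askitas}). Relation (ii) of Lemma \ref{group} comes from the $4$-move invariant of Dabkowski and Sahi \cite{DS}. Relation (i) plays the role of the relation which makes Milnor's link group nilpotent \cite{Milnor}.
\end{remark}

We now pass to dimension four. For an invariant set $Z\subset S^3$, let
\[
M(Z)=Z\times\R\,/\,(z,s+1)\sim(\sigma z,s)
\]
be its mapping torus. A curve in a fiber of the boundary is framed by $\partial/\partial s$. The \emph{framing} of a disk bounded by such a curve is its normal Euler number relative to this vector field.

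The next lemma rests on the fact that homotopic arcs in a $4$-manifold are isotopic. The same principle underlies the first proof in \cite{Kim}. For two full twists, the lemma is a form of the tube trick (see \cite[Section 4]{Dukes}).

\begin{lemma}\label{arc}
Let $b,b'$ be frame homotopic handles in $U$. Put $H=\overline{U-Gb}$ and $H'=\overline{U-Gb'}$, and identify $\partial H$ with $\partial H'$ using $b'b^{-1}$ on the handles and the identity elsewhere. Let $R$ be a $4$-manifold glued to $M(H)$ along $M(\partial H)$. If the curve $c=b(\partial D^2\times\{\frac12\})$ in a fiber bounds a $0$-framed disk in $R$, then
\[
R\cup M(H)\cong R\cup M(H').
\]
\end{lemma}

\begin{proof}
Since $b$ is free, $M(Gb)=b\times\R/p\Z$. Cut this set into $b\times[-\epsilon,\epsilon]$ and $h=b\times[\epsilon,p-\epsilon]$. The piece $h$ is a $2$-handle attached to $M(H)$ along $c$ with framing $0$, and
\[
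M(H)\cup h=\overline{M(U)-b\times[-\epsilon,\epsilon]}.
\]
This is the exterior of a framed arc in $U\times(-\frac12,\frac12)\subset M(U)$. The same description holds for $b'$.

The two arcs are homotopic relative to their ends, so they are ambiently isotopic relative to the boundary. An ambient isotopy changes the path of frames by a homotopy, and $\pi_1SO(3)\to\pi_1SO(4)$ is injective. So the isotopy matches the normal framings as well. We obtain a diffeomorphism $M(H)\cup h\cong M(H')\cup h$ which is the given identification on the boundary.

A neighborhood of the $0$-framed disk is a copy of $h$ in $R$. Extend the diffeomorphism by the identity over the rest of $R$.
\end{proof}

\begin{lemma}\label{zeroframed}
Let $W$ be a $4$-manifold with a boundary component $\partial E_k\times S^1$. If a meridian of $k$ bounds a $0$-framed disk in $W$, then $W\cup(E_k\times S^1)\cong W\cup(E_O\times S^1)$, where meridians and longitudes are matched.
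\end{lemma}

\begin{proof}
Take $p=1$ and $U=B^3$. Then $E_k$ and $E_O$ are the exteriors of a knotted and an unknotted handle, each with the Seifert framing. Passing a handle through itself changes its framing number by $\pm2$, so these two handles are frame homotopic. Apply Lemma \ref{arc}.
\end{proof}

We will also use Gompf's fishtail lemma \cite[Lemma 2.2]{Gompf10}. Let $T$ be a torus in a hypersurface $Y$ of a $4$-manifold. Suppose that a curve $a\subset T$ bounds an embedded disk whose interior misses $T$ and whose framing relative to $T$ is $\pm1$. Then cutting along $Y$ and regluing by a power of the Dehn twist along $T$ parallel to $a$ preserves the diffeomorphism type.

\begin{theorem}\label{balanced}
Let $k$ be a $G$-knot, and let $W$ be an oriented $4$-manifold with a boundary component $M(\partial E_k)$. Suppose that two meridians of $k$ bound disjoint disks in $W$ with framings $e$ and $-e$. Then:
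\begin{enumerate}
\item $W\cup M(E_k)\cong W\cup_\psi(T^2\times D^2)$ for some gluing map $\psi$;
\item if $p=1$ and $|e|\le1$, then $W\cup(E_k\times S^1)\cong W\cup(E_O\times S^1)$, where meridians and longitudes are matched.
\end{enumerate}
\end{theorem}

\begin{proof}
The boundary $M(\partial E_k)$ is a trivial bundle of meridians over a torus. So the boundaries of the two disks can be moved to any two distinct meridians without changing the framings. It follows that the boundary of a twice-punctured disk in a fiber, whose punctures are meridians of $k$, bounds an embedded disk with framing $e-e=0$.

Let $b$ be a strap of $k$ in $U$, and choose $\nu(k)$ to be a product along $b$ and disjoint from $H=\overline{U-Gb}$. Apply the previous observation to the twice-punctured disk $b(D^2\times\{\frac12\})\cap E_k$. The resulting $0$-framed disk lies in $R=W\cup M(\overline{E_k-H})$. By Lemma \ref{arc}, a strap move from $k$ to $k'$ gives
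\[
W\cup M(E_k)\cong W\cup M(E_{k'}).
\]
The new gluing is induced by an equivariant diffeomorphism $\partial E_k\to\partial E_{k'}$ preserving the orientation and the oriented meridians. The hypothesis persists, so we may replace $k$ by any equivalent $G$-knot.

Suppose that $p=1$. By Theorem \ref{unknotting} we may replace $k$ by $O$, which proves (i). The resulting gluing differs from the one in (ii) by a power of the Dehn twist along $\mu\times S^1$ parallel to the meridian $\mu$. If $e=\pm1$, the fishtail lemma removes this twist. If $e=0$, then (ii) is Lemma \ref{zeroframed}.

It remains to prove (i) for $p>1$. Choose complex coordinates in which $\sigma$ is diagonal. Let $\Omega=T^2\times(0,1)$ be the complement of the Hopf link $z_1z_2=0$; we may assume that $k\subset\Omega$. Put
\[
\Lambda=\pi_1(\Omega/G)\cong\Z^2,\qquad\Lambda_0=\pi_1(\Omega),\qquad\text{so that }\Lambda/\Lambda_0=G.
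\]
Since $k$ is connected, the class $\xi\in\Lambda$ of $k/G$ generates $\Lambda/\Lambda_0$. Homotopic knots in $\Omega/G$ differ by crossing changes. So, by Theorem \ref{unknotting}, $\xi$ determines $k$ up to $\sim$.

Pushing a coherent strap across a component of the Hopf link is a strap move, and it changes $\xi$ by twice a meridian of that component. Hence we may change $\xi$ by any element of $2\Lambda_0$, which contains $2p\Lambda$. In a suitable basis, $\xi=(a,0)$ with $\gcd(a,p)=1$. Replace it by $(a,2p)=d\zeta$, where $\zeta$ is primitive and $d\in\{1,2\}$.

Let $k_0$ be the preimage of a straight simple closed curve of class $\zeta$ in $(T^2/G)\times\{\frac12\}$. It is connected, and it is an orbit of a circle subgroup of $T^2$ containing $G$. So $\sigma$ is isotopic to the identity on $E_{k_0}$, and $M(E_{k_0})\cong E_{k_0}\times S^1$ as bundles over $S^1$. If $d=1$, take $k=k_0$ and apply the case $p=1$.

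If $d=2$, take $k$ to be the preimage of a $(2,1)$-cable of $k_0/G$. Then $E_k=J\cup E_{k_0}$, where $J$ is a $2$-strand cable space. A meridian of $k_0$ bounds a twice-punctured disk in $J$, and hence a $0$-framed disk in $W\cup M(J)$. By Lemma \ref{zeroframed}, we may replace $E_{k_0}\times S^1$ by $E_O\times S^1$.

Now $W$ is glued to a bundle over $S^1$ with fiber $J\cup E_O$. This fiber is the exterior of a possibly trivial torus knot $k_1$, with the same meridian as $k$. The monodromy acts trivially on the homology of the boundary, and such a diffeomorphism of a torus knot exterior is isotopic to the identity. So the bundle is $E_{k_1}\times S^1$, and the case $p=1$ applies again.
\end{proof}

The Gluck twist supplies the disks required in Theorem \ref{balanced}.

\begin{lemma}\label{poles}
Let $S$ be an embedded surface, possibly disconnected, which meets a $2$-knot $K$ transversely in exactly two points. Then $S$ persists as an embedded surface in the Gluck twist along $K$. Its normal Euler number changes by $+1$ at one of the two points and by $-1$ at the other. The signs can be assigned in either order.
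\end{lemma}

\begin{proof}
Trivialize $\nu(K)$ so that $S\cap\nu(K)$ consists of the normal disks at the two poles. The gluing map fixes the boundaries of these disks, so they can be filled in again in the reglued $S^2\times D^2$. The derivative of $r_\theta$ rotates the oriented tangent plane by $\theta$ at one pole and by $-\theta$ at the other. This gives the change in the Euler numbers. Interchanging the poles interchanges the signs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K,T,D,k$ be the data of an admissible operation. Then $K$ is a tube sum of a link $L\subset X-\nu(T)$, each component of which meets $D$ at most twice. By \cite{HMY,Melvin}, the Gluck twist along a tube sum of a link is diffeomorphic to the result of twisting along all the components of the link. Applying this in $X$ and in $X(k)$, it suffices to show that $X(k)_L\cong X_L$.

Let $W$ be the exterior of $T$, twisted along all the components of $L$. Then
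\[
X_L=W\cup(E_O\times S^1),\qquad X(k)_L=W\cup(E_k\times S^1).
\]
First twist along the components which meet $D$ in zero or two points. By Lemma \ref{poles}, $D$ persists as a $0$-framed disk. Let $D'$ be a disjoint parallel copy of it. Each remaining component meets each of $D$ and $D'$ once.

Twist along these remaining components, choosing the signs in Lemma \ref{poles} alternately. Then $D$ and $D'$ become disjoint disks in $W$ with framings $e$ and $-e$, where $e\in\{0,1\}$. Theorem \ref{balanced}(ii) gives $X(k)_L\cong X_L$. This proves the first assertion, and the diffeomorphism preserves orientation.

Now let $K$ be a generalized satellite. It is obtained by admissible operations from a satellite $K'$ whose companion $C'$ and pattern $P'$ are obtained by admissible operations from $C$ and $P$. The first assertion gives
\[
X_K\cong X_{K'},\qquad X_{C'}\cong X_C,\qquad S^4_{P'}\cong S^4_P.
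\]
By Theorem \ref{kim}, in even degree $X_{K'}\cong X\#S^4_{P'}\cong X_P$. In odd degree, $X_{K'}\cong X_{C'}\#S^4_{P'}\cong X_{C\#P}$.
\end{proof}

For the remaining proofs we recall Montesinos' twins \cite{Montesinos}. A \emph{twin} is a regular neighborhood of two $2$-knots which meet transversely in two points of opposite signs. It is diffeomorphic to the exterior of the Clifford torus $T_0\subset S^3\subset S^4$. Under this diffeomorphism, the meridians $e_1,e_2$ of the two spheres are push-offs of the two standard curves on $T_0$. Montesinos proved that every multiplicity one surgery on $T_0$ gives $S^4$. Therefore:
\begin{equation}\label{mont}
\text{a homotopy sphere which is the union of a twin and $T^2\times D^2$ is $S^4$.}
\end{equation}

Let $K$ be the deform-spin of $k$ by a deformation $g$, and let $A$ be the sphere about which it is spun. A regular neighborhood of $K\cup A$ is a twin $\mathcal W$, and its complement is the mapping torus of $g$. A meridian of $k$ in a fiber is a meridian of $K$.

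For a twist-roll spin, $g$ is a Dehn twist along a boundary-parallel torus. So the mapping torus is $E_k\times S^1$, glued to $\mathcal W$ by a map depending only on the numbers of twists and rolls. For $k=O$ the sphere $K$ is unknotted. Taking $D$ to be a normal disk of $K$ exhibits twist-roll spins as torus satellites, as stated in the introduction.

\begin{proof}[Proof of Theorem \ref{deform}]
Let $g$ be isotopic to a map $\sigma$ of finite order. If $k$ is trivial, we may take $\sigma$ to be the identity. In any case $\sigma$ acts trivially on $H_1(\partial E_k)$, so it acts on $\partial E_k$ as a translation and extends to a periodic map of $(S^3,k)$.

A power of $\sigma$ which fixes a point of $k$ fixes all of $k$. So $\langle\sigma\rangle$ acts freely on $k$, by the Smith conjecture \cite{MB}. Smooth finite group actions on $S^3$ are conjugate to orthogonal ones \cite{DL}. Thus we may assume that $k$ is a $G$-knot, and
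\[
S^4_K=\mathcal W_K\cup M(E_k).
\]

Apply Lemma \ref{poles} to two parallel normal disks of $K$. They become disjoint disks in $\mathcal W_K$ with framings $1$ and $-1$. By Theorem \ref{balanced}(i), $S^4_K\cong\mathcal W_K\cup_\psi(T^2\times D^2)$. Applying Lemma \ref{poles} to $A$ shows that $\mathcal W_K$ is again a twin. So $S^4_K\cong S^4$ by \eqref{mont}.

Finally, twists and rolls are isotopic to the identity, which gives (i). Every diffeomorphism of a hyperbolic knot exterior is isotopic to an isometry, by Mostow--Prasad rigidity and Waldhausen's theorem \cite{Waldhausen}. The isometry group is finite, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{miyazawa}]
Let $E$ be the exterior of the $(-2,3,7)$ pretzel knot, with meridian $\mu$ and longitude $\lambda$. For the $1$-roll spin, $S^4=\mathcal W\cup(E\times S^1)$. The meridians of $K$ and $A$ are $\mu$ and $\lambda+\epsilon s$, where $s$ is the class of the circle factor and $\epsilon=\pm1$.

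Let $\widetilde E$ be the double cyclic cover of $E$, with boundary curves $\tilde\mu$ and $\tilde\lambda$ over $2\mu$ and $\lambda$. Miyazawa's sphere is
\[
\Sigma=\widetilde{\mathcal W}\cup(\widetilde E\times S^1),
\]
where $\widetilde{\mathcal W}$ is a twin with $e_1=\tilde\mu$ and $e_2=\tilde\lambda+\epsilon s$.

With the usual chirality, filling $E$ along $18\mu+\lambda$ gives a lens space \cite{FS80}. Hence the $18$-fold cyclic cover of $E$ is the exterior of a knot $k\subset S^3$. The deck group acts freely and orthogonally on $S^3$, and the meridian of $k$ is a lift of $18\mu+\lambda$.

Choose $f:\widetilde E\to\R/\Z$ representing the class which takes the value $1$ on $\tilde\mu$ and $0$ on $\tilde\lambda$, and which defines the further cyclic covers. The map
\[
\widetilde E\times S^1\to\R/\Z,\qquad(x,\theta)\mapsto f(x)-9\epsilon\theta
\]
is a fibration. Its fiber is the $9$-fold cyclic cover $E_k$ of $\widetilde E$, and its monodromy generates the deck group $G=\Z/9$. Thus $\widetilde E\times S^1=M(E_k)$, and the meridian of $k$ is
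\[
9\tilde\mu+\tilde\lambda+\epsilon s=9e_1+e_2.
\]

On the Clifford torus, the $(9,1)$ curve is unknotted in $S^3$. So its push-offs into the two hemispheres of $S^4$ bound disjoint disks in $\widetilde{\mathcal W}$. We may choose these disks to be exchanged by the reflection in $S^3$, and then their framings are opposite. By Theorem \ref{balanced}(i) and \eqref{mont}, $\Sigma\cong S^4$.
\end{proof}

\end{document}
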